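\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbf{C}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}

\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{rk}{Remark}

\begin{document}

\title[Threefolds of Kodaira dimension zero]{On the generalized Hodge conjecture for threefolds of Kodaira dimension zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\it Abstract}: Let $X$ be a smooth complex projective threefold without holomorphic 3-forms. Grothendieck's generalized Hodge conjecture predicts that $H^3(X,\Q)$ is supported on a divisor. This is classical when $X$ is uniruled. We prove it for every such threefold of Kodaira dimension zero. In particular, if a finite group acts on a Calabi-Yau threefold without fixing the 3-form, then the invariant part of $H^3$ is supported on a divisor. For a threefold of Kodaira dimension zero with no holomorphic forms, Bloch's conjecture on 0-cycles becomes equivalent to the finite dimensionality of the motive. We prove both for a family of quotients of quintics whose canonical class has order 5. \bigskip

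\section{Introduction}

All varieties are defined over $\C$, and cohomology has rational coefficients unless others are indicated. For a smooth projective variety $X$ we write $A^i(X)$ and $A_i(X)$ for the Chow groups tensored with $\Q$, $A_0(X)_0$ for the 0-cycles of degree 0, $h(X)$ for the Chow motive and $\kappa(X)$ for the Kodaira dimension. The subspace $N^1H^i(X)\subset H^i(X)$ consists of the classes which vanish on some nonempty Zariski open set. It is a Hodge substructure with no part of type $(i,0)$.

Let $X$ be a threefold with $p_g(X)=h^{3,0}(X)=0$. The conjectures of Grothendieck [Gro], of Bloch and of Kimura [Ki] predict the following.

(a) $N^1H^3(X)=H^3(X)$. Equivalently, the Abel-Jacobi map sends the algebraically trivial 1-cycles onto the intermediate Jacobian of $X$.

(b) If moreover $h^{1,0}(X)=h^{2,0}(X)=0$, then $CH_0(X)=\Z$.

(c) The motive $h(X)$ is finite dimensional.

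\noindent In the other degrees the generalized Hodge conjecture for a threefold follows from the Lefschetz theorems, so (a) is the whole of that conjecture for $X$. The analogue of (a) for a surface is the theorem on $(1,1)$-classes, and a proof of the analogue of (b) has been announced in [OAI]. In dimension 3 already (a) is open.

Statement (a) holds if $X$ is uniruled, i.e. if $\kappa(X)=-\infty$ (see [B-S]). For $\kappa(X)=0$ the most recent results are those of L. Barbieri-Viale [BV]. They cover the threefolds with a smooth minimal model, the finite quotients of abelian threefolds (by means of Markman's theorem on Weil classes) and a family of quotients of Borcea-Voisin threefolds. The quotients of general Calabi-Yau threefolds by automorphisms with isolated fixed points are singled out there as an open case. Related Hodge substructures, cut out by an involution, were shown to be supported on a divisor by F. Bardelli [Ba] for intersections of four quadrics and by C. Voisin [Vo1] for quintics.

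The purpose of this paper is to prove (a) for all threefolds with $\kappa(X)=0$ and $p_g(X)=0$.

As in [Vo1], the families of curves which we need come from Noether-Lefschetz loci in a linear system of surfaces. The same loci were used by Voisin [Vo3] and B. Totaro [To] for the integral Hodge conjecture when the canonical bundle is trivial. In that case their expected dimension is 0. On a minimal model with torsion canonical class and $q=p_g=0$ it is at least $\chi(\sO_X)\ge 1$. We have to show that these loci exist, and that the curves they carry account for all of $H^3(X)$.

In \S 2 we prove a maximal rank statement for a subbundle of a flat bundle (Proposition 1). Its proof is the argument given for the Ax-Schanuel theorem by Bl\'azquez-Sanz, Casale, Freitag and Nagloo [BCFN]. The idea of producing Hodge loci from Ax-Schanuel theorems is due to Eterovi\'c-Scanlon [E-S] and Khelifa-Urbanik [K-U].

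In \S 3 we apply Proposition 1 twice, to the cohomology of a surface of high degree and to that of its complement. This gives a numerical criterion for (a), see Theorem 1.

In \S 4 we deduce the main result (Theorem 2), together with its consequences for group actions and for products with a curve. We do not prove (b) or (c) in general. We show that they are equivalent when $\kappa(X)=0$ and $X$ has no holomorphic forms (Corollary 3).

In \S 5 we describe a family of quotients of quintic threefolds by a group of order 5. For these we combine Theorem 2 with Voisin's method of spreading cycles [Vo4] and obtain (b) and (c) as well (Theorem 3).

\section{Flat bundles with large monodromy}

Let $B$ be a smooth irreducible quasi-projective variety and let $\sH$ be an algebraic vector bundle on $B$ with an integrable algebraic connection $\nabla$. We denote by $G=G_b\subset GL(\sH_b)$ the identity component of the Zariski closure of the monodromy group, and by $\fg=\fg_b$ its Lie algebra. If $C\subset B$ is an irreducible closed curve, the restriction of $\sH$ to the smooth locus of $C$ defines in the same way a subgroup $G_C\subset G$, up to conjugation. A dominant morphism of smooth irreducible varieties has image of finite index on fundamental groups. Hence $G_C$ can be computed on any smooth connected curve dominating $C$.

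\begin{lm} If $b\in B$ is very general, then $G_C$ is normal in $G$ for every irreducible closed curve $C$ through $b$.
\end{lm}

\begin{proof} By stratifying the Hilbert schemes of a compactification of $B$ we see that the smooth loci of the irreducible closed curves of $B$ are the fibres of countably many families $\mathcal C\to T$. We may assume that $T$ is smooth and irreducible and that $\mathcal C\to T$ is smooth and topologically locally trivial. Take $b$ outside the closure of the image of each $\mathcal C$ which does not dominate $B$. A curve $C$ through $b$ then belongs to a dominant family. The image of the fundamental group of a fibre is normal in $\pi_1(\mathcal C)$, and the image of $\pi_1(\mathcal C)$ has finite index in $\pi_1(B)$. So $G$ normalizes $G_C$.
\end{proof}

Let $\sF\subset\sH$ be an algebraic subbundle. For $v\in\sF_b$ define
$$\theta_v: T_bB\to \sH_b/\sF_b,\qquad \theta_v(\xi)=\nabla_\xi\sigma \bmod \sF_b,$$
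where $\sigma$ is any local section of $\sF$ with $\sigma(b)=v$. This map does not depend on $\sigma$, and it depends linearly on $v$.

\begin{prop} Assume that

(i) $\fg=[\fg,\fg]$;

(ii) $G_C=G$ for every irreducible closed curve $C$ through a very general point of $B$;

(iii) $\fg_b v+\C v=\sH_b$ for a general point $(b,v)$ of the total space of $\sF$.

\noindent Then, for general $(b,v)$, the map $\theta_v$ is injective or surjective.
\end{prop}

\begin{proof} Suppose that no $\theta_v$ is injective. It is enough to find one which is surjective. Consider the open subset of the total space of $\sF$ where $\theta_v$ has the largest rank. There the horizontal lifts of the kernels of the $\theta_v$ form a nonzero subbundle of the tangent bundle. Choose $(b,v)$ in this open set, with $b$ as in (ii) and $v$ as in (iii), and integrate a local section of the subbundle which does not vanish at $(b,v)$. We get a nonconstant holomorphic disc in $B$, centred at $b$, along which the parallel transport of $v$ stays in $\sF$.

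Let $P$ be the variety of pairs $(u,\phi)$, where $u\in B$ and $\phi:\sH_b\to\sH_u$ is a linear isomorphism. It carries the algebraic 1-form $\Omega=\phi^{-1}\nabla\phi$, with values in $\End(\sH_b)$, and
\begin{equation}
d\Omega=-\Omega\wedge\Omega .
\end{equation}
Parallel transport lifts our disc to a disc $\Delta$ in $P$ on which $\Omega$ vanishes. Let $A$ be the Zariski closure of $\Delta$. It is irreducible, and $\phi(v)\in\sF_u$ for all $(u,\phi)\in A$. Let $A^0\subset A$ be a smooth dense open subset on which the spaces $\fh_a=\Omega(T_aA)$ have constant dimension. The complement of $A^0$ in $\Delta$ is discrete.

By (1) the Lie derivative of $\Omega|_{A^0}$ along a local vector field in $\ker\Omega|_{A^0}$ is 0. Therefore the morphism $a\mapsto\fh_a$, from $A^0$ to a Grassmannian, has zero derivative in the directions of $\ker\Omega$. It is then constant on $\Delta\cap A^0$, and by density on $A^0$. Call $\fh$ its value. If $\xi,\eta$ are local vector fields on $A^0$ with $\Omega(\xi)$ and $\Omega(\eta)$ constant, then (1) gives $\Omega([\xi,\eta])=[\Omega(\xi),\Omega(\eta)]$. Hence $\fh$ is a Lie algebra.

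Fix $a=(u,\phi)\in\Delta\cap A^0$ with $u\ne b$. The pull-back of $\sH$ to $A^0$ is tautologically trivial, with connection $d+\Omega$. So its monodromy at $a$ lies in the connected Lie subgroup of $GL(\sH_b)$ with Lie algebra $\fh$. Let $\bar\fh$ be the Lie algebra of the Zariski closure of this subgroup. There is an irreducible curve in $A$ through $a$ and $(b,\mathrm{id})$, and it dominates a curve through $b$. Since $\phi$ is a parallel transport, (ii) gives $\fg\subset\bar\fh$. By Chevalley's theorem $[\bar\fh,\bar\fh]=[\fh,\fh]$ (see [Bo, 7.9]). From (i) we get
$$\fg=[\fg,\fg]\subset[\fh,\fh]\subset\fh .$$

Finally $\phi(v)$ is a section of $\sF$ over $A^0$, and its covariant derivative is $\phi(\Omega v)$. At the point $a$ this shows that the image of $\theta_{\phi(v)}$ contains $\phi(\fg v)$ modulo $\sF_u$. As $\phi(v)\in\sF_u$, it follows from (iii) that $\theta_{\phi(v)}$ is surjective.
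\end{proof}

\section{Surfaces of high degree in a threefold}

In this section $Y$ is a normal projective threefold with isolated rational singularities, such that
$$H^1(Y,\sO_Y)=0\quad\text{and}\quad H^0(Y,T_Y)=0 .$$
Here $T_Y$ is the sheaf of derivations of $\sO_Y$. Note that $Y$ is Cohen-Macaulay. Let $X\to Y$ be a projective resolution which is an isomorphism over the smooth locus. Fix a very ample divisor $H$ on $Y$ and denote its pull-back to $X$ by the same letter. The integer $m$ will always be sufficiently large.

Let $B\subset|mH|$ be the open set of the smooth surfaces which avoid the singular points of $Y$, and let $p:\sS\to B$ be the universal family. We view the fibres $S=S_b$ also as surfaces in $X$. Since $H^2(Y,\sO_Y(-mH))=0$, we have $H^1(S,\sO_S)=0$. Hence $H^1(S)=H^3(S)=0$ and $p_g(S)=\chi(\sO_Y)-\chi(-mH)-1$. On the other hand $\dim B=\chi(mH)-1$. The Riemann-Roch theorem on $X$ gives
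\begin{equation}
\dim B-p_g(S)=\chi(\sO_X)-\tfrac12 m^2\,K_X\cdot H^2 .
\end{equation}

For smooth $Y$ the following result is due to M. Green [Gr]. We give a direct proof, which allows singular points.

\begin{prop} The period map of $R^2p_*\Q$ is an immersion at a general point of $B$.
\end{prop}

\begin{proof} It suffices to find one point at which it is an immersion. Fix a finite morphism $\pi:Y\to\P^3$ with $\pi^*\sO(1)=\sO_Y(H)$. The sheaf $\sE=\pi_*\sO_Y$ is locally free and $\pi_*\omega_Y=\sE^\vee(-4)$. Let $R$ be the homogeneous coordinate ring of $\P^3$ and let $M$ be the finitely generated graded $R$-module $\bigoplus_k H^0(\sE^\vee(k))$. We fix a presentation of $M$, with generators $e_j$. None of these data depends on $m$.

Let $S'\subset\P^3$ be the Fermat surface $\sum x_i^m=0$, in a general system of coordinates $x_0,\dots,x_3$. By Kleiman's transversality theorem $S=\pi^{-1}(S')$ belongs to $B$. On $S$ there is an exact sequence
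$$0\to\pi^*T_{S'}\to\pi^*T_{\P^3}|_S\overset{\epsilon}{\longrightarrow}\sO_S(mH)\to0 ,$$
where $\epsilon(\sum v_i\,\partial/\partial x_i)=\sum x_i^{m-1}v_i$. The map $\epsilon\circ d\pi$ identifies $\sO_S(mH)$ with the normal bundle of $S$. Let $t\in H^0(Y,mH)$ be a direction in the kernel of the differential of the period map. We have to prove that $t|_S=0$.

An element $\omega\in H^0(\omega_Y(mH))=M_{m-4}$ restricts to a section of $K_S$, whose cup product with the Kodaira-Spencer class of $t$ is 0 in $H^1(T_S\otimes K_S)$. By the normal bundle sequence there is $v_\omega\in H^0(T_Y|_S\otimes K_S)$ such that
\begin{equation}
t\,\omega=\epsilon(d\pi(v_\omega))\quad\text{on } S .
\end{equation}

First we show that $t=\sum x_i^{m-1}y_i$ with $y_i\in H^0(Y,H)$. View $t\in H^0(\sE(m))$ as a homomorphism $M\to R$ of degree $m$, and let $I=(x_0^{m-1},\dots,x_3^{m-1})$. As $H^1(K_S)=0$, the Euler sequence allows us to write the right side of (3) as $\sum x_i^{m-1}v_i$, with $v_i\in H^0(K_S(H))$. Taking the trace to $S'$, whose equation lies in $I$, we get $t(M_{m-4})\subset I$. So the product of $t(e_j)$ with any form of degree $m-4-\deg e_j$ lies in $I$. These products have degree $2m-4$, while the Gorenstein ring $R/I$ has its socle in degree $4m-8$. Therefore $t(e_j)\in I$. Write
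$$t(e_j)=\sum_i x_i^{m-1}y_{ij},\qquad \deg y_{ij}=\deg e_j+1 .$$
If $\sum r_je_j=0$ is one of the defining relations of $M$, then the forms $\sum_j r_jy_{ij}$ give a syzygy of the $x_i^{m-1}$. Their degree is less than $m-1$, so they vanish. Thus $e_j\mapsto y_{ij}$ defines a homomorphism $M\to R$ of degree 1, i.e. a section $y_i\in H^0(\sE(1))=H^0(Y,H)$, and $t=\sum x_i^{m-1}y_i$.

Let $y=\sum y_i\,\partial/\partial x_i\in H^0(\pi^*T_{\P^3}|_S)$, so that $\epsilon(y)=t|_S$. By (3) the section $\omega y-d\pi(v_\omega)$ belongs to
$$H^0(S,\pi^*T_{S'}\otimes K_S)=H^0(S',\Omega^1_{S'}\otimes\sE^\vee).$$
By the conormal sequence of $S'$ and Serre's vanishing theorem, for large $m$ this space has dimension $c=h^0(\P^3,\Omega^1_{\P^3}\otimes\sE^\vee)$. Let $\bar y$ be the image of $y$ in the cokernel of the injective map $d\pi:T_Y|_S\to\pi^*T_{\P^3}|_S$. We conclude that $\omega\bar y=0$ for all $\omega$ in a subspace of $H^0(\omega_Y(mH))$ of codimension at most $c$.

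Fix $a$ such that $\omega_Y(aH)$ is globally generated. Any curve in $S$ imposes at least $m-a+1>c$ conditions on $H^0(\omega_Y(mH))$. Hence $\bar y$ has finite support, and by Hartogs' theorem $y=d\pi(y')$ with $y'\in H^0(T_Y|_S)$. Since $T_Y$ is reflexive, $H^1(T_Y(-mH))=0$ by the lemma of Enriques-Severi-Zariski. So $H^0(T_Y|_S)$ is a quotient of $H^0(T_Y)=0$. It follows that $y=0$ and $t|_S=0$.
\end{proof}

The complement of $B$ in $|mH|$ is the union of the hyperplanes defined by the singular points of $Y$ and of an irreducible hypersurface $\mathcal D$. The general member of $\mathcal D$ has a single node, at a smooth point of $Y$. Let $V\subset R^2p_*\Q$ be the local system spanned by the corresponding vanishing cycles. It is orthogonal to the image of $H^2(X)$.

\begin{lm} We have $R^2p_*\Q=V\oplus V^\perp$ as variations of Hodge structure. Moreover

(i) $V^\perp$ becomes constant on a finite \'etale cover $B'$ of $B$ which is a rational variety;

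(ii) the period map of $V$ is generically an immersion, $V^{1,1}\neq0$ and $\rank V\ge5$;

(iii) the monodromy group of $V$ is Zariski dense in $O(V)$.
\end{lm}

\begin{proof} Let $T\supset B$ be the complement of the hyperplanes in $|mH|$. These are linearly independent, so $T$ is the product of a torus and an affine space (or a projective space, if $Y$ is smooth). The kernel $\Pi$ of $\pi_1(B)\to\pi_1(T)$ is generated by loops around $\mathcal D$, and these act as the reflections in the vanishing cycles. Thus $V^\perp$ is the space of $\Pi$-invariants, and $V$ is the sum of the images of the $\gamma-1$, for $\gamma\in\Pi$. The action of $\pi_1(B)$ on $H^2(S)$ is semisimple [De1, 4.2.6], hence so is that of the normal subgroup $\Pi$. Therefore $V$ and $V^\perp$ are complementary. They have no irreducible constituent in common, so they are subvariations.

The monodromy group of $V^\perp$ is a quotient of the abelian group $\pi_1(T)$, and the identity component of its Zariski closure is semisimple [De1, 4.2.9]. So it is finite. Connected finite \'etale covers of $T$ are rational, and this gives (i).

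The Hodge structure of a variation with finite monodromy is locally constant. By Proposition 2 the space $T_bB$ then injects into $\Hom(V^{2,0},V^{1,1})$ for general $b$. As $\dim B$ is large, we get (ii). In particular the monodromy of $V$ is infinite, and so is the image of $\Pi$ in $O(V)$: otherwise there would be finitely many vanishing cycles, permuted by $\pi_1(B)$.

Since $\mathcal D$ is irreducible, the vanishing cycles form one orbit under $\pi_1(B)$. We claim that they form one orbit under $\Pi$. The surfaces singular at a fixed smooth point of $Y$ form a linear space on which the above hyperplanes are still independent. The surfaces with just one node are a dense open subset of it. Hence $\pi_1(T)$ is generated by loops of one-nodal surfaces. When it is pushed off $\mathcal D$, such a loop preserves the vanishing cycle $\delta$ of the node up to sign. So the stabilizer of $\pm\delta$ maps onto $\pi_1(B)/\Pi$. As the reflection in $\delta$ sends $\delta$ to $-\delta$, the claim follows. By [De2, 4.4.2], a group generated by the reflections in one of its orbits, which spans $V$, is finite or Zariski dense in $O(V)$. This proves (iii).
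\end{proof}

Now let $W=H^3(X)/N^1H^3(X)$, and consider the exact sequence of mixed Hodge structures
$$0\to H^3(X)\to H^3(X-S)\to H^2(S)(-1)\to H^4(X).$$
The last map vanishes on $V(-1)$. Taking the inverse image of $V(-1)$ and dividing by $N^1H^3(X)$ we obtain an extension of variations of mixed Hodge structure on $B$
\begin{equation}
0\to W\to E\to V(-1)\to0 ,
\end{equation}
in which $W$ is constant. The Gauss-Manin connection has regular singularities. Hence the flat bundles attached to $V$ and $E$, with their Hodge filtrations, are algebraic.

\begin{lm} The identity component of the Zariski closure of the monodromy group of $E$ is $SO(V)\ltimes\Hom(V,W)$.
\end{lm}

\begin{proof} The Zariski closure lies in $O(V)\ltimes\Hom(V,W)$ and maps onto $O(V)$. Its intersection with $\Hom(V,W)$ is stable under $O(V)$, so it equals $\Hom(V,W')$ for a rational subspace $W'\subset W$. Suppose that $W'\ne W$, and push (4) out by a nonzero linear form on $W$ which vanishes on $W'$. The resulting extension of local systems has reductive algebraic monodromy, and therefore it splits.

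The linear form is the cup product with a class $w\ne0$ in $H^3(X)$ orthogonal to $N^1H^3(X)$. As $H^1(X)=0$, the cup product polarizes $H^3(X)$ and is nondegenerate on every Hodge substructure. Hence $w\notin N^1H^3(X)$.

Since $R^3p_*\Q=0$, the pull-back of $w$ to $\sS$ has a class $c(w)\in H^1(B,R^2p_*\Q)$ in the Leray spectral sequence. Modulo $H^2(X)$ it is the obstruction to lifting $w$ to a flat section of the local system $H^3(X,S)$, which is dual to $H^3(X-S)$. So the splitting means that the component of $c(w)$ in $H^1(B,V)$ is 0.

The component in $H^1(B,V^\perp)$ is 0 too. It is enough to check this on $B'$, by pairing with each flat section $\alpha$ of $V^\perp$. Choose smooth projective compactifications $\bar p:\bar\sS\to\bar B$ of $\sS\times_BB'\to B'$ such that $\bar\sS$ maps to $X$. By the global invariant cycle theorem [De1, 4.1.1] $\alpha$ comes from a class $\bar\alpha\in H^2(\bar\sS)$. The pairing of $c(w)$ with $\alpha$ is the restriction of $\bar p_*(w\cup\bar\alpha)\in H^1(\bar B)$, and this group vanishes because $\bar B$ is rational.

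Thus $c(w)=0$. Let $U$ be the intersection of $B$ with a general line. It is an affine curve, so $H^3(\sS_U)=H^1(U,R^2p_*\Q)$ and $w$ vanishes on $\sS_U$. But $\sS_U\to X$ is birational. Hence $w\in N^1H^3(X)$, a contradiction.
\end{proof}

\begin{thm} Let $Y$, $X$ and $H$ be as above. Assume that $K_X\cdot H^2=0$ and $\chi(\sO_X)>0$. Then $N^1H^3(X)=H^3(X)$.
\end{thm}

\begin{proof} Suppose that $W\ne0$, and put $r=\dim V^{0,2}$. From (2) we get
\begin{equation}
\dim B>p_g(S)\ge r .
\end{equation}
We apply Proposition 1 to $F^1V\subset V$ and to $F^2E\subset E$. Let us check its hypotheses for $E$; those for $V$ are obtained by putting $W=0$.

By Lemma 3 we have $G=SO(V)\ltimes\Hom(V,W)$. The Lie algebra $\mathfrak{so}(V)$ is simple and $V$ is an irreducible nontrivial module. This gives (i). It also shows that a connected normal subgroup of $G$ with nontrivial image in $SO(V)$ is equal to $G$. If $C$ passes through a very general point, then the period map of $V$ is not constant on $C$, by Lemma 2 (ii). So $G_C$ has nontrivial image in $SO(V)$, and $G_C=G$ by Lemma 1. This gives (ii). A general $e\in F^2E_b$ maps to a vector $v\in F^1V_b$ with $v^2\ne0$, because $V^{1,1}\ne0$. Then $\fg e$ is the inverse image of $v^\perp$, which gives (iii).

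For $v\in F^1V_b$ write $\theta_v$ for the map attached to $V$, and $\theta'_v$ for the map attached to $E$ and to a lift $e\in F^2E_b$ of $v$. The map $\theta'_v$ does not depend on the lift, since $F^2W$ consists of flat sections of $F^2E$. By Griffiths transversality both maps depend only on the class of $v$ in $F^1V_b/F^2V_b=V_b^{1,1}$.

By (5) the map $\theta_v$ is never injective, so it is surjective for general $(b,v)$. For general $(b,v)$ the rank of $\theta'_v$ is either $\dim B$ or $r+\dim W_\C/F^2W$. Therefore the conditions
\begin{equation}
\rank\theta_v=r,\qquad \rank\theta'_v>r
\end{equation}
hold on a nonempty Zariski open subset of $F^1V$.

Real classes are Zariski dense in $V_b^{1,1}$, so (6) holds for some real class $v$ of type $(1,1)$. We now use Green's density argument (see [Vo2, 5.3.4]). Since $\theta_v$ is surjective, parallel transport is a submersion at $(b,v)$ from the bundle of real $(1,1)$-classes to $V_{b,\R}$. After a small change of $b$ and $v$ we may then assume that $v$ is a rational class of type $(1,1)$ which satisfies (6). The germ $N\subset B$ along which $v$ stays of type $(1,1)$ is smooth, and $T_bN=\ker\theta_v$.

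Let $e$ be a flat rational section of $E$ near $b$ which lifts $v$. For $u\in N$ the class of $e$ modulo $F^2E_u$ belongs to $W_\C/F^2W$. This defines a holomorphic map
$$\nu:N\to W_\C/F^2W .$$
By the theorem on $(1,1)$-classes, $v$ is the class of a $\Q$-divisor $D_u$ on $S_u$, and $D_u$ is homologically trivial as a 1-cycle of $X$. The Abel-Jacobi invariant of a cycle is the class of the extension of Hodge structures which it defines (see [J, \S 9]). So $\nu(u)$, taken modulo $W$, is the image in $W_\C/(F^2W+W)$ of the Abel-Jacobi invariant of $D_u$. The invariant of an algebraically trivial cycle comes from $N^1H^3(X)$, and has image 0. Moreover the group of 1-cycles modulo algebraic equivalence is countable. Hence $\nu$ takes countably many values, and it is constant.

Let $w_0\in W_\C$ represent this constant. Then $e-w_0$ is a flat lift of $v$ which lies in $F^2E$ along $N$. Therefore $\theta'_v$ vanishes on $T_bN=\ker\theta_v$, and $\rank\theta'_v\le r$. This contradicts (6).
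\end{proof}

\section{Threefolds of Kodaira dimension zero}

Let $X$ be a smooth projective threefold. The quotient $H^3(X)/N^1H^3(X)$ is a birational invariant, because the image of $H^3(X)$ in the cohomology of an open set $U$ is the lowest weight part of $H^3(U)$ [De1, 3.2.17]. If $\kappa(X)=0$, then by the minimal model program and the abundance theorem $X$ is birational to a projective threefold $Y$ with terminal singularities and torsion canonical class (see [K-M] and [Ka2]). Terminal singularities of threefolds are isolated and rational.

\begin{thm} Let $X$ be a smooth projective threefold with $\kappa(X)\le0$ and $p_g(X)=0$. Then $N^1H^3(X)=H^3(X)$. Hence $X$ satisfies the generalized Hodge conjecture.
\end{thm}

\begin{proof} If $\kappa(X)=-\infty$, then $X$ is uniruled, its 0-cycles are supported on a surface, and the result is in [B-S]. Let $\kappa(X)=0$. We may assume that $X$ is a resolution of a minimal model $Y$, as in \S 3.

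Suppose first that $q(X)=0$. Since $Y$ is not ruled, the identity component of its automorphism group is an abelian variety of dimension at most $q(X)$ [Ma]. So $H^0(Y,T_Y)=0$. The exceptional divisors of $X\to Y$ lie over points and $K_Y$ is torsion, hence $K_X\cdot H^2=0$. Finally
$$\chi(\sO_X)=1+h^{2,0}(X)>0 ,$$
and Theorem 1 applies.

Suppose now that $q(X)>0$. By [Ka1, 8.3] the Albanese map $Y\to A$ becomes a product $F\times A'\to A'$ over a finite \'etale cover $A'$ of $A$. The singularities of $Y$ are isolated, so $F$ and $Y$ are smooth. A nontrivial character of $\pi_1(A)$ has no cohomology. Hence $H^*(Y)$ is a free $H^*(A)$-module on Hodge substructures $P^j\subset H^j(Y)$ which lift the invariant parts of the $H^j(F)$. We have $P^1=0$ because $A$ is the Albanese variety, and then $P^3=0$ by the hard Lefschetz theorem on $F$. Thus
$$H^3(Y)=H^3(A)\oplus\big(H^1(A)\otimes P^2\big).$$
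Since $p_g=0$, we have $\dim A\le2$ and $P^2$ is of type $(1,1)$. So both summands are spanned by products of classes in $H^1(A)$ with divisor classes, and they lie in $N^1H^3(Y)$.
\end{proof}

\begin{cor} Let $Z$ be a smooth projective threefold with $\kappa(Z)=0$, for instance a Calabi-Yau threefold. If $\Gamma$ is a finite group of automorphisms of $Z$ with $H^{3,0}(Z)^\Gamma=0$, then $H^3(Z)^\Gamma\subset N^1H^3(Z)$.
\end{cor}

\begin{proof} A resolution $X$ of $Z/\Gamma$ has $\kappa(X)\le0$ and $p_g(X)=0$. Let $U\subset Z$ be a small invariant open set. An invariant class of $Z$ restricts to a class of lowest weight in $H^3(U)^\Gamma=H^3(U/\Gamma)$, and this comes from $H^3(X)$. By Theorem 2 it vanishes after shrinking $U$.
\end{proof}

\begin{cor} If $X$ is as in Theorem 2 and $C$ is a smooth projective curve, then the Hodge conjecture holds for the fourfold $X\times C$.
\end{cor}

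\begin{proof} Only the Hodge classes in $H^3(X)\otimes H^1(C)$ are not covered by the Lefschetz theorems. By Theorem 2 there is a smooth projective surface $D$, possibly disconnected, with a morphism $j:D\to X$ such that $j_*H^1(D)=H^3(X)$. By semisimplicity these classes lift to Hodge classes in $H^1(D)\otimes H^1(C)$, which are classes of divisors.
\end{proof}

The same argument gives the following fact. Let $Z$ be a smooth projective threefold and let $L\subset N^1H^3(Z)$ be a Hodge substructure. Then
\begin{equation}
\parbox{0.8\textwidth}{every Hodge class in $L\otimes L\subset H^6(Z\times Z)$ is the class of a cycle supported on $D\times D$, for some divisor $D\subset Z$.}
\end{equation}
Such a cycle acts as 0 on $A_0(Z)$, because 0-cycles can be moved off $D$. The next corollary is obtained from (7) by a known argument (compare [BV, Cor. 1.3], where the generalized Hodge conjecture is a hypothesis).

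\begin{cor} Let $X$ be a smooth projective threefold with $\kappa(X)=0$ and $h^{i,0}(X)=0$ for $i=1,2,3$. Then $CH_0(X)=\Z$ if and only if $h(X)$ is finite dimensional.
\end{cor}

\begin{proof} The even cohomology of $X$ is algebraic and $H^1(X)=H^5(X)=0$. By Theorem 2 and (7) the diagonal $\Delta_X$ is homologous to $[X\times x]+\Theta$, where $x$ is a point and $\Theta$ is supported on $D\times X$ for a divisor $D$. The correspondence $\Delta_X-[X\times x]-\Theta$ acts as the identity on $A_0(X)_0$. If $h(X)$ is finite dimensional, this correspondence is nilpotent [Ki, 7.5]. So $A_0(X)_0=0$, and $CH_0(X)=\Z$ by Roitman's theorem on torsion. The converse is proved in [G-G].
\end{proof}

\begin{rk} For a Calabi-Yau threefold the right side of (2) is 0 and the conclusion of Theorem 1 is false. So the hypothesis $\chi(\sO_X)>0$ cannot be weakened to $\chi(\sO_X)\ge0$. If $\kappa(X)>0$, the right side of (2) is negative for large $m$, and our method gives no information.
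\end{rk}

\section{Examples}

In this section we describe a family of threefolds of Kodaira dimension zero for which all of (a), (b) and (c) hold. Their minimal models are singular and have Picard number 1.

Let $\Gamma=\mu_5$ act on $\P^4$ by $x_i\mapsto\zeta^ix_i$, with indices in $\Z/5\Z$. Let $Q$ be the space spanned by the monomials $\prod x_i^{a_i}$ of degree 5 with $\sum ia_i\equiv1 \pmod 5$. It contains the Klein quintic $\sum x_i^4x_{i+1}$, so its general member is smooth. Let $Z$ be a smooth quintic with equation $f\in Q$.

The fixed points of $\Gamma$ on $Z$ are the five coordinate points $P_i$, and the weights on each tangent space are $2,3,4$. By the criterion of Reid-Tai, $Z/\Gamma$ has terminal singularities. The group acts on $H^{3,0}(Z)$ by a nontrivial character, because it fixes $dx_0\wedge\dots\wedge dx_4$ but not $f$. So the canonical class of $Z/\Gamma$ has order 5, and a resolution $X$ of $Z/\Gamma$ has $\kappa(X)=0$ and no holomorphic forms. By the Lefschetz fixed point formula each nontrivial element of $\Gamma$ has trace $-1$ on $H^3(Z)$. Therefore
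$$\dim H^3(Z)^\Gamma=(204-4)/5=40 .$$

Let $K$ be the function field of $Q$ and let $Z_K$ be the generic quintic of the family. We write $\Delta_g$ for the graph of $g\in\Gamma$.

\begin{lm} The group $A^3(Z_K\times Z_K)$ is spanned by the graphs $\Delta_g$ and by external products of cycles on $Z_K$.
\end{lm}

\begin{proof} Let $\Sigma\subset\P^4\times\P^4$ be the set of pairs $(x,y)$ which do not impose independent conditions on $Q$. Over the complement of $\Sigma$ the triples $(f,x,y)$ with $f(x)=f(y)=0$ form a vector bundle. Hence the Chow ring of $(Z_K\times Z_K)-\Sigma$ is generated by the two hyperplane classes. By the localization sequence it is enough to show that $\Sigma\cap(Z_K\times Z_K)$ is the union of the $\Delta_g$, the $P_i\times Z_K$, the $Z_K\times P_i$ and a set of dimension at most 2.

For $i\ne j$ the space $Q$ contains a monomial $x_i^ax_j^{5-a}$ with $1\le a\le4$. So, if $(x,y)\in\Sigma$ and neither point is a $P_i$, then $x$ and $y$ have the same nonzero coordinates. On these coordinates $y_i=\tau_ix_i$, and all the monomials of $Q$ which involve only these coordinates take the same value at $\tau$. There are three cases.

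Suppose that no coordinate vanishes. Each $x_{i-1}x_{i+1}/x_i^2$ is a ratio of two monomials of $Q$, as one sees by multiplying both terms by a suitable cube $x_j^3$. Then $\tau_{i+1}/\tau_i$ does not depend on $i$, and $\tau\in\Gamma$.

Suppose that only $x_j$ vanishes. The monomials
$$x_{j+1}^4x_{j+2},\quad x_{j+2}^4x_{j+3},\quad x_{j+3}^4x_{j+4},\quad x_{j+1}^3x_{j+4}^2$$
belong to $Q$, and the matrix of their exponents has determinant 125. So there are finitely many $\tau$ up to scalars, while $x$ varies in a surface.

If at least two coordinates vanish, then $x$ and $y$ lie on the same curve, cut on $Z_K$ by a coordinate plane. Thus the last two cases give sets of dimension at most 2.
\end{proof}

\begin{thm} Let $Z$ be a smooth quintic with equation in $Q$ and let $X$ be a resolution of $Z/\Gamma$. Then $CH_0(X)=\Z$ and $h(X)$ is finite dimensional.
\end{thm}

\begin{proof} We follow the method of [Vo4]. The field $\bar K$ is isomorphic to $\C$, so Corollary 1 and (7) apply to $Z_{\bar K}$. They give a correspondence $\Theta$, supported on the square of a divisor, which acts on $H^3$ as the projector onto the $\Gamma$-invariants. In $\ell$-adic cohomology this projector commutes with the Galois group of $K$. After averaging the conjugates of $\Theta$ we may then assume that $\Theta$ is defined over $K$. By Lemma 4
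$$\Theta=\sum_{g\in\Gamma}c_g\Delta_g+\Theta'\qquad(c_g\in\Q),$$
where $\Theta'$ is a combination of external products. Note that $\Theta'$ acts as 0 both on $H^3$ and on 0-cycles of degree 0.

Letting both sides act on the nonzero space of invariants in $H^3$ we find $\sum c_g=1$. Letting them act on an invariant class $z\in A_0(Z_{\bar K})_0$ we find $0=(\sum c_g)z=z$. Therefore
$$\sum_{g\in\Gamma}\big([gx]-[gy]\big)=0$$
for any two points $x,y$ of $Z_{\bar K}$. By specialization the same relation holds on every smooth quintic $Z$ of the family. The rational map $Z\dashrightarrow X$ induces a $\Gamma$-invariant surjection $A_0(Z)_0\to A_0(X)_0$, so $A_0(X)_0=0$. Roitman's theorem gives $CH_0(X)=\Z$, and $h(X)$ is finite dimensional by Corollary 3.
\end{proof}

\begin{rk} Corollary 1 also applies to abelian threefolds and to products of a K3 surface with an elliptic curve. For example, let $\mu_3$ act on an abelian threefold $A$ with tangent eigenvalues $\zeta,\zeta,\zeta^2$. Then $H^3(A)^{\mu_3}$ is the space of Weil classes considered in [BV, Ex. 2.2], and we find again that it is supported on a divisor, without using the Hodge conjecture for abelian fourfolds.
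\end{rk}

\end{document}
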